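\documentclass[draftcls,onecolumn,11pt]{IEEEtran}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newenvironment{remark}{\begin{rem}}{\hspace*{\fill}$\diamondsuit$\end{rem}}

\newcommand{\KM}{\mathit{KM}}
\newcommand{\Km}{\mathit{Km}}
\newcommand{\Kl}{\mathit{Kl}}
\newcommand{\Kp}{\mathit{Kp}}
\newcommand{\Ks}{\mathit{Ks}}

\begin{document}

\title{The Coding Gap of Monotone Turing Machines is Logarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A universal Turing machine with one-way input and output tapes assigns two
code lengths to a string $x$. One is the length of the shortest program
whose output starts with $x$. The other is the negative logarithm of
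Solomonoff's a priori probability, to which all such programs contribute.
For binary strings of length at most $n$, the largest difference between
the two was known only to lie between the orders $\log\log n$ and $\log n$.
We show that it is $\log n+O(\log\log n)$, that a single lower
semicomputable sequence attains this value on a set of lengths of density
one, and that the prefix complexity of the length is the least upper
semicomputable bound in terms of the length. The same gap separates the
machine definition of monotone complexity from Levin's definition, and
strict process complexity from process complexity.

{\em Index Terms}---
Monotone complexity, a priori probability, process complexity,
coding theorem, semicomputability.
\end{abstract}

\section{Introduction}
\label{sect.intro}

The coding theorem says that a universal prefix machine halts with output
$x$ with probability $2^{-K(x)+O(1)}$, where $K$ is prefix complexity
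\cite{LV08}. The shortest program thus carries a fixed share of the weight
of all programs. In sequence prediction the output has no end, and the
prefix machine gives way to a {\em monotone Turing machine}, which reads
and writes on one-way tapes \cite{So64,LV08,Hu06,WSH11}. The shortest
program whose output starts with $x$ has length $\Km(x)$, and all these
programs together have weight $M(x)=2^{-\KM(x)}$. Solomonoff's theory of
induction is based on $M$. Prediction by the single shortest explanation,
studied by Hutter \cite{Hu06}, is based on $\Km$. We call $\Km(x)-\KM(x)$
the {\em coding gap}.

There are several relatives of $\Km$. Levin \cite{Le73} defined monotone
complexity by means of enumerable relations, and we write $\Kl$ for his
version. (The literature uses the symbol $\Km$ for both.) Schnorr
\cite{Sc73} introduced process complexity $\Kp$, and the processes of
\cite{ZL70} lead to strict process complexity $\Ks$ \cite{Da09}. All
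definitions are given in Section~\ref{sect.prel}. Up to additive constants,
\begin{equation}\label{eq.order}
\KM\leq\Kl\leq\Kp\leq\Ks\leq K,
\qquad
\Kl\leq\Km\leq\Ks .
\end{equation}

It is classical that the coding gap of a string of length $n$ is at most
$K(n)+O(1)$, hence at most $\log n+O(\log\log n)$. Levin conjectured that
$\Kl-\KM$ is bounded. G\'acs \cite{Ga83} refuted this. Over an infinite
alphabet he showed that the bound $K(n)$ is essentially optimal, but for
binary strings he obtained only a very slowly growing lower bound. Day
\cite{Da11} raised it to $c\log\log n$, for every $c<1$ and infinitely many
$n$; expositions are in \cite{DH10,SUV17}. By \eqref{eq.order} these are
also lower bounds on the coding gap, and we know of no better one in the
literature. The other result closest to ours is again due to Day
\cite{Da09}, who proved that $\Ks-\Kp$ can be of order $\log\log n$. In
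both cases the upper bound is exponentially larger than the lower bound.
We show that in both cases the upper bound is the true one.

\begin{theorem}\label{thm.main}
Let $F$ be $\Km$ or $\Ks$, let $G$ be $\KM$, $\Kl$ or $\Kp$, and put
$\Delta(x)=F(x)-G(x)$.

(i) There is a lower semicomputable binary sequence $\omega$ such that
\[
\Delta(\omega_{1:n})=\log n+O(\log\log n)
\]
for all $n$ outside a set of density zero (Lemmas~\ref{lem.upper}
and~\ref{lem.sequence}).

(ii) An upper semicomputable function $g:\mathbb N\to\mathbb N$ satisfies
$\Delta(x)\leq g(|x|)+O(1)$ for all binary strings $x$ if and only if
$K(n)\leq g(n)+O(1)$ for all $n$ (Lemmas~\ref{lem.upper}
and~\ref{lem.least}).
\end{theorem}

By \eqref{eq.order}, each of the six differences $\Delta$ lies between
$\Km-\Kp$ and $K-\KM$, up to a constant. The lemmas bound the former from
below and the latter from above.

For large $n$, some length between $n/2$ and $n$ is not exceptional in
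Item (i). This gives the first part of the next statement. In its second
part, sufficiency comes from Lemma~\ref{lem.upper}. For necessity, take an
integer $c$ with $\KM(x)\leq|x|+c$ for all $x$ and apply Item (ii) to the
function $g(n+c)$.

\begin{corollary}
(i) We have $\max_{|x|\leq n}\Delta(x)=\log n+O(\log\log n)$ as
$n\to\infty$.

(ii) A nondecreasing upper semicomputable $g:\mathbb N\to\mathbb N$
satisfies $\Km(x)\leq\KM(x)+g(\lceil\KM(x)\rceil)+O(1)$ for all $x$ if and
only if $K(n)\leq g(n)+O(1)$ for all $n$.
\end{corollary}

The coding gap stays bounded along every sequence that is random for a
computable measure \cite{Le73,Hu06}. Along $\omega$, in contrast, the
shortest program for the first $n$ bits carries only a fraction
$n^{-1+o(1)}$ of their a priori probability, for most $n$. The cause is
that a machine has to decide what to print before it reads on. Levin's
relations are free of this constraint. The theorem shows that the two
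definitions of monotone complexity are far apart, and it does not
determine the size of $\Kl-\KM$.

\section{Preliminaries}\label{sect.prel}

Strings and sequences are binary, $|x|$ is the length of $x$, and
$\omega_{1:n}$ consists of the first $n$ bits of $\omega$. Two strings are
{\em comparable} if one is a prefix of the other. Logarithms have base 2,
and $\lambda$ is Lebesgue measure. A function is {\em upper (lower)
semicomputable} if it is the pointwise limit of a nonincreasing
(nondecreasing) computable sequence of rational-valued functions. A
sequence $\omega$ is lower semicomputable if the real number $0.\omega$ is.

A {\em monotone Turing machine} is a deterministic machine with work tapes,
an instruction that reads the next input bit, and an instruction that
appends one bit to the output. It need not halt. We say that $q$ is a
{\em program} for $x$ if the machine, on inputs starting with $q$, produces
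the output $x$ and has read exactly $q$ at the moment it does so. Fix a
universal monotone Turing machine $U$. As in \cite{LV08,Hu06}, let
\[
\Km(x)=\min_q|q|,\qquad M(x)=\sum_q2^{-|q|},\qquad \KM(x)=-\log M(x),
\]
where $q$ ranges over the programs for $x$ on $U$. Then $M(x)$ is the
probability that the output on a random input starts with $x$. The
function $M$ is lower semicomputable, and its sum over any set of pairwise
incomparable strings is at most 1.

A {\em monotone relation} is a computably enumerable set of pairs $(p,y)$
in which comparable first components have comparable second components.
It assigns to $x$ the least $|p|$ such that $p$ is paired with an extension
of $x$. A {\em process} is a partial computable map $P$ on strings such
that $P(p)$ is a prefix of $P(p')$ whenever both are defined and $p$ is a
prefix of $p'$. It assigns to $x$ the least $|p|$ with $P(p)=x$. A process
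is {\em strict} if its domain is closed under prefixes. Each of these three
classes has a member that is optimal up to an additive constant, and these
members define $\Kl$, $\Kp$ and $\Ks$, respectively \cite{DH10}.

The inequalities \eqref{eq.order} are standard. Those involving $\Km$ hold
because the pairs of programs and outputs of $U$ form a monotone relation,
and because a machine can evaluate a strict process on the bits read so
far, print what is new, and then read another bit. Directly from the
definitions,
\begin{equation}\label{eq.prefix}
\Km(x)\leq\Km(xb),\qquad \Kp(x)\leq\Kp(xb)+O(1)
\end{equation}
for every bit $b$. For the second inequality, delete the last bit of every
nonempty value of the optimal process; the result is again a process.

We use the coding theorem in the following form \cite{LV08}: if $f$ is a
nonnegative lower semicomputable function on strings or on integers with a
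finite sum, then $K\leq-\log f+O(1)$. We also use
$K(n)\leq\log n+2\log\log n+O(1)$ for $n\geq2$.

\section{The gap is at most logarithmic}

The next lemma is known, see \cite{Ga83,LV08}. We include a proof to show
that it applies to the machine definition.

\begin{lemma}\label{lem.upper}
For every string $x$,
\begin{itemize}
\item $K(x)\leq\KM(x)+K(|x|)+O(1)$,
\item $\Km(x)\leq\KM(x)+K(\lceil\KM(x)\rceil)+O(1)$.
\end{itemize}
\end{lemma}

\begin{IEEEproof}
The function $2^{-K(|x|)}M(x)$ is lower semicomputable and has sum at
most 1. The coding theorem gives the first item.

For the second, given $k$, enumerate the strings $y$ with $M(y)>2^{-k}$ and
maintain a list of pairwise incomparable ones. If the new string is a
prefix of an entry, ignore it. If it properly extends an entry, let it
replace that entry. Otherwise append it to the list. The list always has
fewer than $2^k$ entries, and an entry changes only by growing. A monotone
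machine can therefore read a self-delimiting description of $k$, read $k$
more bits that name a position in the list, and print the entry in that
position as it grows. Hence $M(x)>2^{-k}$ implies
$\Km(x)\leq k+K(k)+O(1)$. Take $k=\lceil\KM(x)\rceil+1$.
\end{IEEEproof}

\section{The gap is logarithmic along a sequence}

We approximate $\omega$ in stages. When $U$ spends a short program on a
prefix of the approximation that ends in a designated bit, we change that
bit, and the program is lost. Provoking an allocation and then abandoning
it is the idea behind the games of \cite{Ga83,Da09,Da11}. Here we arrange
that the losses at all lengths are disjoint, while using only three bits
of $\omega$ for each length that is attacked. Our own descriptions are
subintervals of $[0,1)$, as in arithmetic coding. They are handed out only
after a pointer has passed over them.

A {\em plan} consists of the following computable data:
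\begin{itemize}
\item integers $n_j$ and $g_j\geq0$ for every {\em level} $j\geq1$, with
$n_1\geq3$ and $n_{j+1}\geq n_j+3$;
\item integers $0=h_0<h_1<\cdots$, which divide the levels into
{\em blocks} $J_k=\{j:h_{k-1}<j\leq h_k\}$;
\item positive integers $d_1\leq d_2\leq\cdots$ and positive rationals
$\varepsilon_1,\varepsilon_2,\ldots$.
\end{itemize}
The {\em weight} of a set $J$ of levels is $w(J)=\sum_{j\in J}2^{-g_j}$.
A plan is required to satisfy
\begin{equation}\label{eq.plan}
\varepsilon_k\,w(J_k)\geq4\quad\text{for all }k\geq1,
\qquad\qquad
\sum_{k\geq1}\frac{4^{-d_k}}{\varepsilon_k}\leq\frac1{24}.
\end{equation}

\begin{lemma}\label{lem.plan}
For every plan there are a lower semicomputable sequence $\omega$ and a
constant $c$ with the following property. For every $k$, all levels
$j\in J_k$ outside a set of weight at most $\varepsilon_kw(J_k)$ satisfy
\begin{equation}\label{eq.good}
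\Km(\omega_{1:n_j})>2j+g_j
\qquad\text{and}\qquad
\Kp(\omega_{1:n_j})\leq2j+2d_k+c .
\end{equation}
\end{lemma}

\begin{IEEEproof}
For $j\in J_k$ put $m_j=j+d_k$. The sequence $m_j$ is strictly increasing.
An {\em $m$-cell} is an interval $[a4^{-m},(a+1)4^{-m})$ with
$0\leq a<4^m$ an integer. Its {\em address} is $a$ written with $2m$ bits.

The construction moves a pointer $\rho$ from $0$ to the right. The cells
that contain $\rho$ are called {\em current}. From time to time we
{\em mark} a current cell, and the mark is located at the value that $\rho$
has at that moment. No cell is marked twice. Marking a cell does not mark
its subcells or the cells that contain it.

The marks made so far determine an infinite sequence $z(u)$ for every
$u\in[0,1)$:
\begin{itemize}
\item bits $n_j-2$ and $n_j-1$ of $z(u)$ spell the $j$th base-4 digit
of $u$, that is, the last two bits of the address of the $j$-cell
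containing $u$;
\item bit $n_j$ is 1 if the $j$-cell containing $u$ has been marked at a
point $\leq u$, and is 0 otherwise;
\item all other bits are 0.
\end{itemize}
The {\em current string of level $j$} is $z(\rho)_{1:n_j}$. It determines
the current $j$-cell, and its last bit tells whether that cell is marked.
A {\em $j$-break} is a left endpoint of a $j$-cell or the location of the
mark of an $i$-cell with $i\leq j$. We note three consequences of these
definitions.
\begin{itemize}
\item[(a)] If $u<v$ and there is no $j$-break in $(u,v]$, then
$z(u)_{1:n_j}=z(v)_{1:n_j}$.
\item[(b)] No new break appears to the left of $\rho$, and $z(u)$ does not
change once $\rho>u$.
\item[(c)] The number of $j$-breaks never exceeds
$4^j+\sum_{i=1}^j4^i<3\cdot4^j$.
\end{itemize}
Call level $j$ {\em bad} if the current $j$-cell is marked, or if there is
a $j$-break in the current $m_j$-cell or in the $m_j$-cell immediately to
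its left. Call block $J_k$ {\em spoiled} if its bad levels have weight
greater than $\varepsilon_kw(J_k)$.

Initially $\rho=0$ and there are no marks. Stage $s=1,2,\ldots$ has two
steps.

{\em Marking step.} Level $j\leq s$ is {\em hit} if its current string ends
in 0 and has a program of length at most $2j+g_j$ on which $U$ prints it
within $s$ steps. If some level is hit, take the {\em least} such $j$, mark
the current $j$-cell, and record one such program.

{\em Moving step.} If some block $J_k$ with $k\leq s$ is spoiled, take the
least such $k$ and move $\rho$ to the right endpoint of the current
$(h_k+d_k)$-cell. If this makes $\rho=1$, abort the construction.

Both steps are effective.

\begin{claim}\label{claim.kraft}
Programs recorded at different stages are incomparable.
\end{claim}

\begin{IEEEproof}
Let $q$ be recorded at stage $s$ for the string $y$ of level $j$, and let
$q'$ be recorded at stage $s'>s$ for the string $y'$ of level $j'$. Both
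$y$ and $y'$ end in 0. Suppose that $q$ and $q'$ are comparable, and run
$U$ on an infinite input that extends both. The output starts with $y$ and
with $y'$, so these strings are comparable.

If $j\leq j'$, then $y$ is a prefix of $y'$. Thus $y$ is the current string
of level $j$ at the start of stage $s'$, and the current $j$-cell is the
one that was marked at stage $s$. This is impossible, because $y$ ends
in 0.

If $j'<j$, then $y'$ is a proper prefix of $y$. Thus $y'$ was the current
string of level $j'$ at the start of stage $s$. On our infinite input, $U$
prints $y'$ before it prints $y$, hence within $s$ steps. At that moment it
has read exactly $q'$, and $|q'|\leq2j'+g_{j'}$. So level $j'$ was hit at
stage $s$, contrary to the choice of $j$.
\end{IEEEproof}

\begin{remark}
The last paragraph is the only place where we need $U$ to be a machine.
Once $y$ has been printed, the programs for the prefixes of $y$ on that
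input have already shown themselves. A monotone relation or a process may
first describe $y$ by $q$, and much later describe a prefix of $y$ by a
prefix of $q$. The process in Claim~\ref{claim.process} below does just
this.
\end{remark}

\begin{claim}\label{claim.half}
At all times $\rho\leq1/2$. In particular, the construction is never
aborted.
\end{claim}

\begin{IEEEproof}
Consider all stages that are carried out. Let $A_j$ be the union of the
$j$-cells that are ever marked. There are $4^j\lambda(A_j)$ such cells, and
for each of them we recorded a program of length at most $2j+g_j$. By
Claim~\ref{claim.kraft} and Kraft's inequality,
\begin{equation}\label{eq.kraft}
\sum_{j\geq1}2^{-g_j}\lambda(A_j)\leq1 .
\end{equation}
Let $B_j$ be the union of the $m_j$-cells $I$ such that $I$ or its left
neighbor ever contains a $j$-break. By (c), for $j\in J_k$,
\begin{equation}\label{eq.breaks}
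\lambda(B_j)\leq2\cdot3\cdot4^j\cdot4^{-m_j}=6\cdot4^{-d_k}.
\end{equation}
Let $S_k$ be the set of points $u$ for which the levels $j\in J_k$ with
$u\in A_j\cup B_j$ have weight greater than $\varepsilon_kw(J_k)$.
Markov's inequality, with \eqref{eq.plan} and \eqref{eq.breaks}, gives
\[
\lambda(S_k)
\leq\frac{\sum_{j\in J_k}2^{-g_j}\bigl(\lambda(A_j)+\lambda(B_j)\bigr)}
{\varepsilon_kw(J_k)}
\leq\frac14\sum_{j\in J_k}2^{-g_j}\lambda(A_j)
+\frac{6\cdot4^{-d_k}}{\varepsilon_k}.
\]
By \eqref{eq.kraft} and \eqref{eq.plan} we get
$\sum_k\lambda(S_k)\leq1/4+1/4$.

Suppose that the pointer moves because $J_k$ is spoiled. For every
$j\in J_k$, the $(h_k+d_k)$-cell that it leaves lies inside both the
$j$-cell and the $m_j$-cell that were current before the move. This cell is
therefore contained in $A_j\cup B_j$ for every bad $j\in J_k$, and so it is
contained in $S_k$. It follows that $[0,\rho)\subseteq\bigcup_kS_k$ at all
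times.
\end{IEEEproof}

For each $m$ the current $m$-cell changes finitely often, since the pointer
never moves left. For each $j$ only finitely many marks are made at levels
up to $j$. Hence the current string of every level is eventually constant,
and $z(\rho)$ converges bitwise to a sequence $\omega$. A marking step
changes one bit of $z(\rho)$ from 0 to 1. A moving step increases the first
base-4 digit of $\rho$ that it changes, and preserves all bits of $z(\rho)$
before that digit. So the rationals $0.z(\rho)$ are nondecreasing, and
$\omega$ is lower semicomputable.

For the same reasons, every level is eventually always bad or eventually
never bad. In the latter case we call it {\em good}. No block is spoiled at
all large stages. Otherwise the least such block $J_k$ would be chosen in
all late moving steps, and the current $(h_k+d_k)$-cell would change
infinitely often. Thus the levels of $J_k$ that are not good have weight at
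most $\varepsilon_kw(J_k)$. It remains to prove \eqref{eq.good} for good
levels.

Let $j$ be good. Its current string is eventually $\omega_{1:n_j}$, which
ends in 0. If this string had a program of length at most $2j+g_j$, then
$j$ would be hit at all large stages. Each of these stages would mark a new
cell at some level up to $j$, which is impossible. This proves the first
inequality in \eqref{eq.good}. The second follows from the next claim and
the optimality of $\Kp$.

\begin{claim}\label{claim.process}
There is a process $P$ such that, for every good level $j$, some string $p$
of length $2m_j$ has $P(p)=\omega_{1:n_j}$.
\end{claim}

\begin{IEEEproof}
We define $P$ only on addresses of $m_j$-cells, $j\geq1$. The length of
such an address determines $j$. Given the address $p$ of an $m_j$-cell $I$,
run the construction until $\rho$ is at least the right endpoint of $I$.
If that happens and $I$ contains no $j$-break, let $P(p)$ be the common
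value of $z(u)_{1:n_j}$ for $u\in I$. By (a) there is such a common value,
and by (b) it is final. In all other cases $P(p)$ is undefined.

Suppose that $P$ is defined on $p$ and on an extension $p'$ of $p$, the
addresses of an $m_j$-cell $I$ and an $m_{j'}$-cell $I'$. Then
$I'\subseteq I$ and $j\leq j'$. For $u\in I'$, the strings $P(p)$ and
$P(p')$ are the prefixes of the final $z(u)$ of lengths $n_j\leq n_{j'}$.
So $P$ is a process.

Now let $j$ be good, and consider a stage at which $j$ is not bad and its
current string is $\omega_{1:n_j}$. Since 0 is a $j$-break, the current
$m_j$-cell has a left neighbor $I$. The pointer has passed $I$, and neither
of the two cells contains a $j$-break. Thus $P$ is defined on the address
of $I$, and by (a) its value is $z(\rho)_{1:n_j}=\omega_{1:n_j}$.
\end{IEEEproof}

This completes the proof of Lemma~\ref{lem.plan}.
\end{IEEEproof}

\begin{lemma}\label{lem.sequence}
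There is a lower semicomputable sequence $\omega$ such that
\[
\Km(\omega_{1:n})-\Kp(\omega_{1:n})\geq\log n-O(\log\log n)
\]
for all $n$ outside a set that has $O(N/\log N)$ elements below $N$.
\end{lemma}

\begin{IEEEproof}
Take $n_j=3j$ and $h_k=2^k-1$, so that $J_k$ has $2^{k-1}$ elements. Put
\[
g_j=k-1-\lceil\log k\rceil\quad(j\in J_k),\qquad
d_k=2\lceil\log k\rceil+2,\qquad
\varepsilon_k=\frac4k .
\]
Then $g_j\geq0$ and $w(J_k)=2^{\lceil\log k\rceil}\geq k$. Moreover,
$\sum_k4^{-d_k}/\varepsilon_k\leq\frac1{64}\sum_kk^{-3}<\frac1{24}$. So
\eqref{eq.plan} holds. Let $\omega$ be given by Lemma~\ref{lem.plan}. The
levels of a block have equal weights, so \eqref{eq.good} fails for at most
$2^{k+1}/k$ levels in $J_k$. Hence it fails for $O(N/\log N)$ levels
below $N$.

Let $3j\leq n<3j+3$, where both $j$ and $j+1$ satisfy \eqref{eq.good}. This
excludes $O(N/\log N)$ values of $n$ below $N$. If $j\in J_k$, then
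$k=\log n+O(1)$, and \eqref{eq.prefix} gives
\begin{align*}
\Km(\omega_{1:n})&\geq\Km(\omega_{1:3j})>2j+k-1-\lceil\log k\rceil,\\
\Kp(\omega_{1:n})&\leq\Kp(\omega_{1:3j+3})+O(1)\leq2j+4\log k+O(1).
\end{align*}
Subtracting the second line from the first proves the lemma.
\end{IEEEproof}

\section{The bound $K(n)$ is optimal}

\begin{lemma}\label{lem.least}
Let $g:\mathbb N\to\mathbb N$ be upper semicomputable. If
$\Km(x)-\Kp(x)\leq g(|x|)+O(1)$ for all $x$, then $K(n)\leq g(n)+O(1)$ for
all $n$.
\end{lemma}

\begin{IEEEproof}
The function $2^{-g}$ is lower semicomputable. By the coding theorem it
suffices to show that $\sum_n2^{-g(n)}$ converges. Suppose that it
diverges, and fix a residue class modulo 3 on which it diverges.

For $k=1,2,\ldots$ in turn, search for a finite set $L_k$ in this class,
together with integers $\hat g(n)\geq g(n)$ for $n\in L_k$, such that
\[
\sum_{n\in L_k}2^{-\hat g(n)-3k}\geq8 .
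\]
We require the elements of $L_k$ to be at least 3 and to exceed those of
$L_1,\ldots,L_{k-1}$. The search is effective because $g$ is upper
semicomputable. It succeeds because every tail of the series over the
chosen class diverges.

List $\bigcup_kL_k$ as $n_1<n_2<\cdots$, let $J_k=\{j:n_j\in L_k\}$, and
put
\[
g_j=\hat g(n_j)+3k\quad(j\in J_k),\qquad d_k=k+2,\qquad
\varepsilon_k=\frac12 .
\]
Then $w(J_k)\geq8$ and $\sum_k2\cdot4^{-k-2}=1/24$, so this is a plan. By
Lemma~\ref{lem.plan} there are $\omega$ and $c$ such that every block $J_k$
contains a level $j$ with
\[
\Km(\omega_{1:n_j})-\Kp(\omega_{1:n_j})>g_j-2d_k-c\geq g(n_j)+k-4-c .
\]
For large $k$ this contradicts the hypothesis on $g$.
\end{IEEEproof}

\section{Open Problem}

Let $\gamma(n)$ be the largest coding gap among the strings of length
exactly $n$. We have $\gamma(n)\leq K(n)+O(1)$ for all $n$, and
Theorem~\ref{thm.main}(i) gives $\gamma(n)\geq K(n)-O(\log\log n)$ on a set
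of density one. The coding gap is a difference of two upper semicomputable
functions, so Theorem~\ref{thm.main}(ii) need not apply to $\gamma$ itself.
What it shows is that $\gamma$ is within a constant of an upper
semicomputable function if and only if $\gamma(n)=K(n)+O(1)$. Our
construction needs many lengths that can be found effectively. It says
nothing about isolated lengths that lie uncomputably far apart, and there
we expect a machine to be able to reuse its programs.

{\bf Conjecture} The difference $K(n)-\gamma(n)$ is unbounded.

\begin{thebibliography}{99}

\bibitem{Da09}
A.R. Day, On process complexity, in {\em Proc. Computing: The Australasian
Theory Symposium (CATS 2009)}, Conferences in Research and Practice in
Information Technology, vol.~94, 2009.

\bibitem{Da11}
A.R. Day, Increasing the gap between descriptional complexity and
algorithmic probability, {\em Trans. Amer. Math. Soc.}, 363 (2011),
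5577--5604.

\bibitem{DH10}
R.G. Downey and D.R. Hirschfeldt, {\em Algorithmic Randomness and
Complexity}, Springer, New York, 2010.

\bibitem{Ga83}
P. G\'acs, On the relation between descriptional complexity and algorithmic
probability, {\em Theoret. Comput. Sci.}, 22 (1983), 71--93.

\bibitem{Hu06}
M. Hutter, Sequential predictions based on algorithmic complexity,
{\em J. Comput. System Sci.}, 72 (2006), 95--117.

\bibitem{Le73}
L.A. Levin, On the notion of a random sequence, {\em Soviet Math. Dokl.},
14 (1973), 1413--1416.

\bibitem{LV08}
M. Li and P.M.B. Vit\'anyi, {\em An Introduction to Kolmogorov Complexity
and Its Applications}, 3rd ed., Springer, New York, 2008.

\bibitem{Sc73}
C.P. Schnorr, Process complexity and effective random tests,
{\em J. Comput. System Sci.}, 7 (1973), 376--388.

\bibitem{SUV17}
A. Shen, V.A. Uspensky, and N. Vereshchagin, {\em Kolmogorov Complexity and
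Algorithmic Randomness}, Amer. Math. Soc., Providence, 2017.

\bibitem{So64}
R.J. Solomonoff, A formal theory of inductive inference, Parts I and II,
{\em Inform. Control}, 7 (1964), 1--22 and 224--254.

\bibitem{WSH11}
I. Wood, P. Sunehag, and M. Hutter, (Non-)equivalence of universal priors,
arXiv:1111.3854, 2011.

\bibitem{ZL70}
A.K. Zvonkin and L.A. Levin, The complexity of finite objects and the
development of the concepts of information and randomness by means of the
theory of algorithms, {\em Russian Math. Surveys}, 25:6 (1970), 83--124.

\end{thebibliography}

\end{document}
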